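\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\L{{\mathcal L}}
\def\ep{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}

\begin{document}
\title[Thin obstacles for the complex Monge--Amp\`ere equation]
{Optimal regularity and the free boundary in the thin obstacle problem for the complex Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the largest plurisubharmonic function of logarithmic growth in $\C^n$ that stays below a smooth obstacle on $\R^n$. We prove that it is $C^{1,1}$ off the contact set and $C^{1,1/2}$ along $\R^n$, and that its equilibrium measure has a density $\rho$ with $\rho^{2/n}$ Lipschitz. The exponents $1/2$ and $2/n$ are optimal. At a free boundary point, either $\rho$ vanishes to order $n$ or the free boundary is locally a semiconvex graph, which may have corners.
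\end{abstract}
\maketitle

\section{Introduction}

This paper deals with an obstacle problem for the homogeneous complex Monge--Amp\`ere equation in which the obstacle lives on the real subspace of $\C^n$. The problem reads as follows.
\begin{quote}
A smooth function $Q$ on $\R^n$, large at infinity, is prescribed. One looks for the largest plurisubharmonic function $V$ in $\C^n$, growing like $\log|z|$, such that:
\begin{itemize}
\item[a)] On $\R^n$, $V\le Q$.
\item[b)] Away from the contact set $S=\{x\in\R^n: V(x)=Q(x)\}$, $V$ solves $(dd^cV)^n=0$.
\end{itemize}
\end{quote}

The function $V$ is the weighted extremal function, and $\mu=(dd^cV)^n$ the equilibrium measure, of the external field $Q$. They govern the size of weighted polynomials in $n$ real variables (see \cite[Appendix B]{ST}). The measure $\mu$ is the limit distribution of weighted Fekete points and describes the asymptotics of multivariate orthogonal polynomials (see \cite{BBW}). For $n=1$ it is also the limit distribution of the eigenvalues of a random Hermitian matrix.

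The case $n=1$ is the Signorini problem in the plane. There the optimal $C^{1,1/2}$ regularity and the behavior at non-degenerate free boundary points are well understood (see \cite{AC}, \cite{ACS}, \cite{CSS}, and \cite{DKM} for analytic fields). In any dimension, if the obstacle is imposed on all of $\C^n$, the solution is $C^{1,1}$ by a theorem of Berman \cite{B}.

Much less is known for obstacles on real sets when $n\ge2$. Extremal functions of generic real submanifolds are H\"older continuous (\cite{V}, \cite{N}), and Lipschitz if there is no weight and no boundary (\cite{SZ}). The equilibrium measure of a smooth compact real algebraic variety has a bounded density (\cite{BO}). There are formulas for convex bodies with $Q=0$ (\cite{BT2}, \cite{BLMR}) and for special weights (\cite{BLMP}). To our knowledge, three basic questions have remained open for a general smooth field on $\R^n$: whether $V$ is differentiable, whether $\mu$ has a continuous density, and what the edge of its support looks like.

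We answer these questions in every dimension, with no convexity assumption on $Q$. The solution is locally $C^{1,1}$ in $\C^n\setminus S$, and its restriction to $\R^n$ is $C^{1,1/2}$ (Theorem~\ref{thm:reg}). The measure $\mu$ has a density $\rho$, and $\rho^{2/n}$ is Lipschitz (Theorem~\ref{thm:density}). At a free boundary point $x_0$, either $\rho=O(|x-x_0|^n)$, or the free boundary is the graph of a semiconvex function near $x_0$ and $V$ leaves the obstacle exactly like the power $3/2$ of the distance (Theorem~\ref{thm:fb}). For almost every value of the total mass the points of the first kind form a set of zero $(n-2)$-dimensional measure; when $n=2$ there are none (Theorem~\ref{thm:generic}).

The examples in the last section show that the exponents $1/2$ and $2/n$ cannot be improved, and that corners do occur. We treat only the flat subspace $\R^n$, whose translations enter the proofs in an essential way.

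\section{Setting of the problem and known results}

Here we fix the notation, list the facts that we take from the literature, and indicate the idea of the proof.

Points of $\C^n$ are written $z=x+iy$, and $z\cdot w=\sum z_jw_j$. Directions in $\R^n$ are called \emph{tangential}, and $B_r$ always denotes a ball of $\R^n$. We abbreviate plurisubharmonic by psh and put $dd^c=\frac i\pi\partial\bar\partial$. If $E\subset\R$ is a finite union of compact intervals, $g_E$ is the Green function of $\C\setminus E$ with pole at infinity, extended by zero to $E$.

We always assume that $Q\in C^{1,1}_{\rm loc}(\R^n)$ and that $Q(x)/\log|x|\to+\infty$ as $|x|\to\infty$. It will be important to let the total mass vary. For $t\ge0$, let $\L_t$ be the class of psh functions in $\C^n$ with $v\le t\log^+|z|+O(1)$, and set
$$V_t(z)=\sup\{v(z): v\in\L_t,\ v\le Q\text{ on }\R^n\},\qquad u_t(z)=V_t(z)-Q(x).$$
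Thus $V_0=\min Q$ and $V_1=V$. For $t>0$ put
$$S_t=\{x\in\R^n: u_t(x)=0\},\qquad \mu_t=(dd^cV_t)^n .$$

The maximum principle, applied in one variable at a time, gives
\begin{equation}\label{cube}
v(z)\le\max_I v+t\sum_j g_{I_j}(z_j)
\end{equation}
for $v\in\L_t$ and any real cube $I=I_1\times\dots\times I_n$. Taking small cubes, we see that the upper semicontinuous regularization of $V_t$ is at most $Q$ on $\R^n$, so it coincides with $V_t$. We use the following three results.
\begin{itemize}
\item[(1)] (\cite[Appendix B]{ST}, \cite{Kl}) For $t>0$, $V_t$ is psh and $V_t-t\log^+|z|$ is bounded. The measure $\mu_t$ has mass $t^n$ and is supported in the compact set $S_t$.
\item[(2)] (\cite{BT1}) If continuous psh functions $v_k$ converge locally uniformly to $v$, then $(dd^cv_k)^n\to(dd^cv)^n$ weakly.
\item[(3)] (Kiselman's minimum principle, \cite{Ki}) If $\Psi(z,w)$ is psh in $\C^n\times\{\Re w>0\}$ and does not depend on $\Im w$, then $\inf_w\Psi(z,w)$ is psh or identically $-\infty$.
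\end{itemize}

Next we localize. Fix $T\ge1$. By \eqref{cube} there is a function $\psi$ of logarithmic growth that majorizes every $v\in\L_{T+3}$ with $v\le Q$ on $[-1,1]^n$. Fix $R>\sqrt n+2$ so large that $\psi<Q$ on $\R^n\setminus B_{R-2}$. Then, for $0<t\le T+3$,
\begin{equation}\label{loc}
S_t\subset B_{R-2},\qquad\text{and}\qquad v\le V_t\ \text{ whenever } v\in\L_t \text{ and } v\le Q\text{ on }B_R.
\end{equation}
For these $t$, neither $V_t$ nor $S_t$ changes if $Q$ is modified outside $B_R$, as long as it stays larger than $\psi$ there. We may therefore assume that $Q-|x|^2$ is constant for large $|x|$. In particular
$$|D^2Q|\le M\quad\text{in }\R^n$$
for some $M$, in the operator norm. The letters $c,C$ denote positive constants that depend only on $n,Q,T,R$, unless otherwise stated. Since $T$ and $R$ can be taken arbitrarily large, the restrictions on $t$ and $z$ below only serve to make the constants uniform.

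In contrast with the linear problem, there is no local regularity theory to rely on. If $n\ge2$, every locally bounded subharmonic function of $z_1$ solves $(dd^cv)^n=0$. Even the unweighted extremal function of a cube, $\max_j g_{I_j}(z_j)$, fails to be $C^1$ outside the cube. Our estimates are global, and they are expressed through the rate of growth $\sigma=\partial V_t/\partial t$. We shall prove that
$$|\nabla_xu_t|\le C\sigma\qquad\text{and}\qquad |D^2V_t|\le C(1+\sigma^{-1}).$$
In the product of the two bounds $\sigma$ cancels. Hence $|\nabla_xu_t|^2$ is Lipschitz, which accounts for the exponent $1/2$.

\section{Dependence on the Mass}

In this section we compare solutions with different masses. The first lemma contains the counterpart of the tangential semiconvexity of the linear theory (see \cite{AC}, \cite{ACS}).

\begin{lem}\label{lem:basic}
The function $V_t(z)$ is even in $y$, and it is concave and nondecreasing in $t\ge0$. Moreover $V_t+\frac M2(|y|^2-|x|^2)$ is concave in $x$ and convex in $y$. In particular $V_t$ is Lipschitz in $\{|z|\le R\}$, uniformly for $t\le T+3$.
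\end{lem}

\begin{proof}
If $v$ is a competitor for $V_t$, so is $v(\bar z)$. A convex combination of competitors for $V_{t_1}$ and $V_{t_2}$ is a competitor for the same combination of the masses. This proves the first sentence.

For $a\in\R^n$, the function $\frac12[V_t(z+a)+V_t(z-a)-M|a|^2]$ is a competitor for $V_t$. Hence $\partial_a^2V_t\le M|a|^2$ in the sense of distributions. Since $V_t$ is psh, $\partial_a^2V_t+\partial_{ia}^2V_t\ge0$, and so $\partial_{ia}^2V_t\ge-M|a|^2$. The stated concavity and convexity thus hold for the mollifications of $V_t$, which decrease to $V_t$ at every point. They imply the Lipschitz bound, because $\min Q\le V_t\le\psi$.
\end{proof}

For $t>0$ let $\sigma_t(z)\ge0$ be the right derivative of $V_t(z)$ with respect to $t$. By concavity,
\begin{equation}\label{super}
V_\tau(z)\le V_t(z)+(\tau-t)\,\sigma_t(z)\qquad\text{for all }\tau\ge0.
\end{equation}

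We now show that a small change of the obstacle can be paid for with a proportional amount of mass.

\begin{lem}\label{lem:pay}
There is a constant $C_0$ with the following property. Let $v\in\L_t$ satisfy $v\le Q+q$ on $B_R$, where $\|q\|_{C^2(B_{R+1})}\le\ep$. If $\tau=t+C_0\ep\le T+3$, then
$$v(z)-q(x)\le V_\tau(z)\qquad\text{for }|z|\le R.$$
\end{lem}

\begin{proof}
Let $L=R+2$ and $g=g_{[-L,L]}$. The function
$$\log\cosh g(w)=\log\frac{|w-L|+|w+L|}{2L}$$
is subharmonic in $\C$. For $|w|<L$ it is smooth, with Laplacian $(|w^2-L^2|\cosh^2g)^{-1}>0$. Therefore $G(z)=\sum_j\log\cosh g(z_j)$ belongs to $\L_n$, is nonnegative, vanishes on $B_R$, and is strictly psh near $\{|z|\le R+1\}$.

Let $\chi$ be a smooth cut-off function, supported in $\{|z|<R+1\}$ and equal to $1$ on $\{|z|\le R\}$. If $C_0$ is large, $\frac{C_0\ep}{n}G(z)-\chi(z)q(x)$ is psh. Adding it to $v$ we get an element of $\L_\tau$ which is at most $Q$ on $B_R$. By \eqref{loc} this element is at most $V_\tau$, and the lemma follows since $G\ge0$.
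\end{proof}

Suppose that $Q\in C^3$. For $h\in\R^n$, apply the lemma to $v=V_t(\cdot+h)$ and $q=Q(\cdot+h)-Q$. We obtain constants $C_1$ and $r_0\in(0,1]$, with $C_1r_0\le1$, such that
\begin{equation}\label{transl}
u_t(z+h)\le u_{t+C_1|h|}(z)\qquad\text{for }t\le T+2,\quad |z|\le R,\quad |h|\le r_0.
\end{equation}

When $n=1$, $\sigma_t$ is the Green function of the complement of $S_t$ (see \cite{BR}). We need one half of this fact in several variables.

\begin{lem}\label{lem:barrier}
Let $0<t\le T+2$.
\begin{itemize}
\item[(a)] If $v\in\L_1$ is continuous and $v\le0$ on $S_t$, then $\sigma_t\ge v$.
\item[(b)] Let $P$ be a real polynomial of degree at most $2$, with $0\le P\le A$ on $S_t$. If $|P(z)|\le A$, then
$$\sigma_t(z)\ge\frac{|\Im\sqrt{P(z)}|}{2\sqrt A}\ .$$
\item[(c)] $\sigma_t(z)\ge c\dist(z,S_t)$ for $|z|\le R$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $\delta>0$. On the compact set $\bar B_R\cap\{v\ge\delta\}$, which does not meet $S_t$, the function $Q-V_t$ has a positive lower bound. Hence $V_t+\ep(v-\delta)\le Q$ on $B_R$ for small $\ep>0$. By \eqref{loc}, $V_t+\ep(v-\delta)\le V_{t+\ep}$. Let $\ep\to0$ and then $\delta\to0$.

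(b) Take $v=\frac12g_{[0,A]}\circ P$ in (a). Writing $P(z)=-A\sinh^2\omega$ with $\Re\omega\ge0$, we have $v(z)=\Re\omega$ and
$$|\Im\sqrt{P(z)}|=\sqrt A\,|\Re\sinh\omega|\le\sqrt A\,\sinh v(z).$$
It remains to note that $\operatorname{arcsinh}s\ge s/2$ for $0\le s\le1$.

(c) Apply (b) to $P(w)=(w-x)\cdot(w-x)-\dist(x,S_t)^2$ with $A=4R^2$. Here $P(z)=-\dist(z,S_t)^2$.
\end{proof}

\section{Optimal Regularity of the Solution}

Real translations give an upper bound for the tangential second derivatives of $V_t$. To reach the imaginary directions we let the translation depend holomorphically on a point $\zeta$ of the punctured unit disc, in such a way that it is real when $|\zeta|=1$. The resulting estimate is best stated for the Legendre transform
$$U_s(z)=\sup_{t\ge0}\,[V_t(z)-ts],\qquad s>0.$$
The use of automorphisms to bound second differences goes back to Bedford and Taylor \cite{BT1}. The Legendre duality between a family of obstacle problems and a Monge--Amp\`ere equation over the disc was developed by Ross and Witt Nystr\"om for the Hele-Shaw flow (\cite{RW1}, \cite{RW2}).

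\begin{lem}\label{lem:key}
For $z\in\C^n$, $a,b\in\R^n$ and $s>0$,
$$U_s(z+a+ib)+U_s(z-a-ib)\le2U_s(z)+M\Big(|a|^2+\frac{|b|^2}{s}\Big).$$
\end{lem}

\begin{proof}
Define
$$\eta(\zeta)=a+\frac{i\,b}{2\sinh s}\Big(\frac1\zeta-\zeta\Big),\qquad
\kappa(\zeta)=|a|^2+\frac{2a\cdot b}{\sinh s}\Im\zeta+\frac{|b|^2(1-\Re\zeta^2)}{2\sinh^2s}\ .$$
On the unit circle $\eta(e^{i\theta})=a+b\sin\theta/\sinh s$ is real, and the harmonic function $\kappa$ equals $|\eta|^2$. At the point $\zeta=e^{-s}$,
\begin{equation}\label{values}
\eta=a+ib,\qquad \kappa=|a|^2+\frac{e^{-s}}{\sinh s}|b|^2\le|a|^2+\frac{|b|^2}{s}\ .
\end{equation}
Fix $t_1,t_2\ge0$ and set, for $0<|\zeta|\le1$,
$$\Phi(z,\zeta)=\tfrac12\big[V_{t_1}(z+\eta(\zeta))+V_{t_2}(z-\eta(\zeta))+(t_1+t_2)\log|\zeta|-M\kappa(\zeta)\big].$$
This function has the following properties.
\begin{itemize}
\item[(i)] It is continuous, and psh in $(z,\zeta)$ for $0<|\zeta|<1$.
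\item[(ii)] $\Phi(x,\zeta)\le Q(x)$ for $x\in\R^n$ and $|\zeta|=1$, because $D^2Q\le M$.
\item[(iii)] $\Phi(z,\zeta)\le A\,(1+\log^+|\zeta z|)$ for some $A$ independent of $(z,\zeta)$. Indeed, $V_t(w)\le t\log(1+|w|)+O(1)$ and $\zeta\eta(\zeta)$ is bounded.
\end{itemize}

For $r\ge0$ let $\Psi(z,r)=\max_{|\zeta|=e^{-r}}\Phi(z,\zeta)$. By (i), $\Psi$ is continuous and $\Psi(z,\Re w)$ is psh in $\C^n\times\{\Re w>0\}$. In particular $\Psi$ is convex in $r$. By (iii) it is bounded above as $r\to\infty$, so it is nonincreasing in $r$. For $\tau\ge0$ put
$$v_\tau(z)=\inf_{r>0}\,[\Psi(z,r)+\tau r].$$
By Kiselman's principle $v_\tau$ is psh or identically $-\infty$. Letting $r\to0$ and using (ii), we get $v_\tau\le Q$ on $\R^n$. Choosing $r=\log|z|$ and using (iii), we get $v_\tau\le A+\tau\log|z|$ for $|z|>1$. Therefore $v_\tau\le V_\tau$.

Now fix $z$, and choose $\tau\ge0$ so that $-\tau$ is a subgradient of $\Psi(z,\cdot)$ at $s$. The infimum that defines $v_\tau(z)$ is then attained at $r=s$, and
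$$\Phi(z,e^{-s})\le\Psi(z,s)=v_\tau(z)-\tau s\le V_\tau(z)-\tau s\le U_s(z).$$
Insert \eqref{values} and take the supremum over $t_1$ and $t_2$.
\end{proof}

We record two consequences. Note that $V_t\le U_s+ts$ everywhere. By \eqref{super}, equality holds at $z$ if $s=\sigma_t(z)$. Hence, whenever $\sigma_t(z)>0$,
\begin{equation}\label{second}
V_t(z+w)+V_t(z-w)-2V_t(z)\le M\Big(1+\frac1{\sigma_t(z)}\Big)|w|^2\qquad\text{for all }w\in\C^n.
\end{equation}
Also, since $U_s$ is even in $y$, the lemma applied at a real point gives
\begin{equation}\label{vertical}
V_t(x+iy)\le U_s(x)+ts+\frac{M|y|^2}{2s}\qquad\text{for all }s>0.
\end{equation}

\begin{thm}\label{thm:reg}
Let $0<t\le T+2$.
\begin{itemize}
\item[(a)] $V_t\in C^{1,1}_{\rm loc}(\C^n\setminus S_t)$, and $|D^2V_t(z)|\le C/\dist(z,S_t)$ for almost every $z$ with $|z|<R$.
\item[(b)] If $Q\in C^3$, the tangential gradient $F=\nabla_xu_t$ exists at every point of $\C^n$, and $|F|F$ is Lipschitz in $\{|z|<R\}$ with constant $C$. In particular $\nabla_xV_t\in C^{1/2}_{\rm loc}(\C^n)$, the restriction of $V_t$ to $\R^n$ is locally $C^{1,1/2}$, and
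\begin{equation}\label{upper32}
0\le Q(x)-V_t(x)\le C\dist(x,S_t)^{3/2}\qquad\text{in }B_R.
\end{equation}
\end{itemize}
\end{thm}

\begin{proof}
Suppose that the second differences of a continuous psh function $v$ are at most $\Lambda|w|^2$ at all points of an open set. Then $\partial_w^2v\le\Lambda|w|^2$ there, in the sense of distributions, and $\partial_w^2v\ge-\partial_{iw}^2v\ge-\Lambda|w|^2$. So $|D^2v|\le\Lambda$ in that set. Part (a) now follows from \eqref{second} and Lemma~\ref{lem:barrier}(c).

To prove (b) we first work in $D=\{|z|<R,\ y\ne0\}$. There $F$ is locally Lipschitz by (a), and bounded by Lemma~\ref{lem:basic}. From \eqref{transl} and \eqref{super},
$$u_t(z+h)-u_t(z)\le V_{t+C_1|h|}(z)-V_t(z)\le C_1|h|\,\sigma_t(z)$$
for small real $h$. Thus
$$|F|\le C_1\sigma_t .$$
By \eqref{second}, the second differences of $V_t$ at a point where $F\ne0$ are at most $C|w|^2/|F|$. Since $F$ is continuous in $D$, it follows that $|DF|\le C/|F|$ almost everywhere in $D\cap\{F\ne0\}$. Consequently
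$$|D(|F|F)|\le2|F|\,|DF|\le C\qquad\text{almost everywhere in }D.$$

Let $z,z'\in D$. If $y\cdot y'\ge0$, the segment from $z$ to $z'$ lies in $D$, and the values of $|F|F$ at its ends differ by at most $C|z-z'|$. If $y\cdot y'<0$, we replace $z'$ by its conjugate, which is closer to $z$ and gives the same value of $F$. Hence $|F|F$ is Lipschitz in $D$. The inverse of the map $p\mapsto|p|p$ is H\"older continuous with exponent $1/2$, so $F$ extends to a $C^{1/2}$ function in $\{|z|<R\}$.

As $u_t$ is Lipschitz, this extension is its tangential gradient in the sense of distributions. Being continuous, it is also the classical one. Finally, the restriction of $u_t$ to $\R^n$ attains its maximum on $S_t$. So $F=0$ on $S_t$, and \eqref{upper32} follows.
\end{proof}

\section{Limiting Profiles and the Equilibrium Measure ($Q\in C^3$)}

We now blow up at a contact point, and read the density of $\mu_t$ from the limit. Define the \emph{contact time}
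$$H(x)=\inf\{t>0: x\in S_t\}\in[0,\infty],$$
the analogue of the exit time of \cite{RW2}. Since $V_t$ is continuous and nondecreasing in $t>0$, we have $S_t=\{H\le t\}$. By \eqref{transl},
\begin{equation}\label{Hlip}
H(x)\le H(x')+C_1|x-x'|\qquad\text{if }H(x')\le T+2\text{ and }|x-x'|\le r_0.
\end{equation}
In particular, if $H(x_0)\le T+1$, then $H<T+2$ in $B_{r_0/2}(x_0)$, and $H$ is Lipschitz there with constant $C_1$.

For $x\in S_t$, Lemma~\ref{lem:basic} shows that the limit
$$k_t(x,y)=\lim_{r\to0^+}\frac{u_t(x+iry)}{r}$$
exists, locally uniformly in $y$. It is even, convex and homogeneous of degree one in $y$. It is therefore nonnegative, and it is the support function of a symmetric compact convex set $K_t(x)\subset\R^n$.

\begin{lem}\label{lem:size}
For $0<t\le T+2$ and $x\in S_t$,
$$c\,(t-H(x))\,|y|\le k_t(x,y)\le\sqrt{2M(t-H(x))}\ |y| .$$
\end{lem}

\begin{proof}
For the lower bound we may assume $H(x)<t$. Let $\tau=(t+H(x))/2$. By \eqref{super}, $u_t\ge u_\tau+(t-\tau)\sigma_t$. Since $k_\tau\ge0$, this gives
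\begin{equation}\label{klow}
k_t(x,y)\ge\frac{t-H(x)}{2}\ \limsup_{r\to0^+}\frac{\sigma_t(x+iry)}{r}\ ,
\end{equation}
and we apply Lemma~\ref{lem:barrier}(c).

For the upper bound, let $\theta<H(x)$. We claim that $U_s(x)\le Q(x)-\theta s$ for small $s$. For $\tau\ge\theta$ we have $V_\tau(x)-\tau s\le Q(x)-\theta s$. If $0\le\tau<\theta$, then $V_\tau(x)-\tau s\le V_\theta(x)<Q(x)$. This proves the claim. By \eqref{vertical},
$$u_t(x+iy)\le(t-\theta)s+\frac{M|y|^2}{2s}$$
for small $s$. If $y$ is small we may take $s=|y|\sqrt{M/(2(t-\theta))}$, and we get $u_t(x+iy)\le\sqrt{2M(t-\theta)}\,|y|$. The same bound holds for $k_t$, and we let $\theta\to H(x)$.
\end{proof}

The formula for the density in the next theorem has the same form as the one found in \cite{BT2} and \cite{BLMR} for convex bodies without weight.

\begin{thm}\label{thm:density}
Let $Q\in C^3$ and $0<t\le T$. Then $\mu_t=\rho_t\,dx$, where
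$$\rho_t(x)=\frac{n!}{(2\pi)^n}\,|K_t(x)|\quad\text{on }S_t,\qquad\rho_t=0\quad\text{on }\R^n\setminus S_t .$$
The function $\rho_t^{2/n}$ is Lipschitz in $\R^n$ with constant $C$. Moreover $\{\rho_t>0\}=\{H<t\}$, and
\begin{equation}\label{rhoup}
\rho_t\le C\,(t-H)_+^{n/2}.
\end{equation}
\end{thm}

\begin{proof}
Define $\rho_t$ by the stated formula, for all $0<t\le T+2$. The last sentence of the theorem is then contained in Lemma~\ref{lem:size}.

Let $x_0\in S_t$ and consider the psh functions
$$v_r(z)=\frac{V_t(x_0+rz)-Q(x_0)-r\nabla Q(x_0)\cdot x}{r}\ .$$
By Theorem~\ref{thm:reg}(b), $\nabla_xu_t(x_0+rz)=O(r^{1/2})$ for bounded $z$. Hence, locally uniformly,
$$v_r(z)=\frac{u_t(x_0+iry)}{r}+O(r^{1/2})\longrightarrow k_t(x_0,y).$$
For a smooth convex function $f(y)$ we have $(dd^cf)^n=n!\,(2\pi)^{-n}\det D^2f\,dx\,dy$. By approximation this holds for every convex $f$, with the Alexandrov measure in place of $\det D^2f\,dy$. The Alexandrov measure of the support function of $K$ is $|K|\delta_0$. Thus
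$$(dd^cv_r)^n\longrightarrow\rho_t(x_0)\,dx\otimes\delta_0(y).$$
Since $(dd^cv_r)^n(E)=r^{-n}\mu_t(x_0+rE)$, we conclude that $\mu_t(B_r(x_0))/|B_r|\to\rho_t(x_0)$. The same is trivially true for $x_0\notin S_t$. A measure on $\R^n$ whose derivative is finite at every point is absolutely continuous, so $\mu_t=\rho_t\,dx$.

Now fix $x$ and let $f(t)=\rho_t(x)^{1/n}$ for $0<t\le T+2$. It vanishes for $t\le H(x)$. For $t>H(x)$, the function $k_t(x,y)$ is concave and nondecreasing in $t$. By the Brunn--Minkowski inequality the same is true of $f$. By Lemma~\ref{lem:size}, $f^2\le C(t-H(x))$, and so
$$0\le(f^2)'=2ff'\le\frac{2f^2}{t-H(x)}\le C\qquad\text{for almost every }t>H(x).$$
Hence $\rho_t(x)^{2/n}$ is Lipschitz in $t$, uniformly in $x$.

Finally, let $t\le T$ and $|h|\le r_0$. If $x+h\in S_t$, then \eqref{transl} shows that $x\in S_{t+C_1|h|}$ and $K_t(x+h)\subset K_{t+C_1|h|}(x)$. In all cases, therefore,
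$$\rho_t(x+h)^{2/n}\le\rho_{t+C_1|h|}(x)^{2/n}\le\rho_t(x)^{2/n}+C|h| .\qedhere$$
\end{proof}

\section{The Structure of the Free Boundary ($Q\in C^4$)}

We define the free boundary to be the set of contact points where the density vanishes,
$$\Gamma_t=S_t\cap\{\rho_t=0\}=\{H=t\}.$$
It contains the boundary of $S_t$ and the boundary of $\supp\mu_t$, both taken in $\R^n$. Its regularity comes from the fact that the contact time is semiconvex.

\begin{lem}\label{lem:semi}
There are positive constants $\Lambda$ and $r_1$ such that $H+\Lambda|x|^2$ is convex in $B_{r_1}(x_0)$ whenever $H(x_0)\le T+1$.
\end{lem}

\begin{proof}
Take $r_1\le r_0/2$. Let $x^1,x^2\in B_{r_1}(x_0)$, $0<\lambda<1$ and $\bar x=\lambda x^1+(1-\lambda)x^2$. Put $h^j=x^j-\bar x$, and choose $t_j$ with $H(x^j)<t_j\le T+2$. Define
\begin{align*}
v&=\lambda V_{t_1}(\cdot+h^1)+(1-\lambda)V_{t_2}(\cdot+h^2),\\
q&=\lambda Q(\cdot+h^1)+(1-\lambda)Q(\cdot+h^2)-Q .
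\end{align*}
Then $v\le Q+q$ on $\R^n$, with equality at $\bar x$. Since $\lambda h^1+(1-\lambda)h^2=0$ and $Q\in C^4$, Taylor's formula gives $\|q\|_{C^2(B_{R+1})}\le C\lambda(1-\lambda)|x^1-x^2|^2$. If $r_1$ is small, Lemma~\ref{lem:pay} applies and yields $Q(\bar x)\le V_\tau(\bar x)$, with
$$\tau=\lambda t_1+(1-\lambda)t_2+\Lambda\,\lambda(1-\lambda)|x^1-x^2|^2$$
for a suitable constant $\Lambda$. Thus $H(\bar x)\le\tau$. Letting $t_j\to H(x^j)$ we obtain the convexity.
\end{proof}

When $H(x)\le T+1$, let $\partial H(x)=\partial(H+\Lambda|\cdot|^2)(x)-2\Lambda x$. This is a nonempty compact convex subset of $\bar B_{C_1}$. It does not depend on $\Lambda$, and it is upper semicontinuous in $x$. Since $H\ge0$ everywhere, after enlarging $\Lambda$ we have
\begin{equation}\label{support}
H(x')\ge H(x)+p\cdot(x'-x)-\Lambda|x'-x|^2\qquad\text{for all }x'\in\R^n,\ p\in\partial H(x).
\end{equation}
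This inequality supplies the polynomials to be used in Lemma~\ref{lem:barrier}.

\begin{lem}\label{lem:nondeg}
Let $H(x)\le T+1$ and $p\in\partial H(x)$.
\begin{itemize}
\item[(a)] If $0\le t<H(x)$, then $Q(x)-V_t(x)\ge c\,(H(x)-t)^{3/2}$.
\item[(b)] If $H(x)<t\le T+1$, then $k_t(x,y)\ge c\,(t-H(x))^{1/2}\,|p\cdot y|$.
\end{itemize}
\end{lem}

\begin{proof}
For $0<\tau\le T+1$ let
$$P_\tau(w)=\tau-H(x)-p\cdot(w-x)+\Lambda\,(w-x)\cdot(w-x).$$
By \eqref{support}, $P_\tau\ge\tau-H\ge0$ on $S_\tau$. Also $|P_\tau|\le C$ in $\{|w|\le R\}$. By Lemma~\ref{lem:barrier}(b), $\sigma_\tau\ge c\,|\Im\sqrt{P_\tau}|$ in that ball.

(a) Take $\tau=(t+H(x))/2$. Then $P_\tau(x)=-(H(x)-t)/2$, and by \eqref{super}
$$Q(x)-V_t(x)\ge V_\tau(x)-V_t(x)\ge(\tau-t)\,\sigma_\tau(x)\ge c\,(H(x)-t)^{3/2}.$$

(b) Take $\tau=t$. As $r\to0^+$,
$$|\Im\sqrt{P_t(x+iry)}|=\frac{r\,|p\cdot y|}{2\sqrt{t-H(x)}}+O(r^2),$$
and the claim follows from \eqref{klow}.
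\end{proof}

We call a point $x_0\in\Gamma_t$ \emph{singular} if $\rho_t(x)=O(|x-x_0|^n)$ as $x\to x_0$, and \emph{regular} otherwise. Our main result on the free boundary can now be stated.

\begin{thm}\label{thm:fb}
Let $Q\in C^4$ and $t>0$, and let $x_0\in\Gamma_t$ be a regular point. After a rotation of $\R^n$ there is a semiconvex, hence Lipschitz, function $f$ such that, in a neighborhood of $x_0$,
$$\Gamma_t=\{x_n=f(x_1,\dots,x_{n-1})\},\qquad S_t=\supp\mu_t=\{x_n\ge f(x_1,\dots,x_{n-1})\}.$$
In that neighborhood, with $d=\dist(x,\Gamma_t)$ and constants that also depend on $x_0$,
\begin{alignat}{2}
c\,d^{3/2}&\le Q-V_t\le C\,d^{3/2}&\qquad&\text{outside }S_t,\label{out}\\
c\,d^{\,n-1/2}&\le\rho_t\le C\,d^{\,n/2}&&\text{in }S_t.\label{in}
\end{alignat}
\end{thm}

\begin{proof}
Take $T\ge t$. Suppose first that $0\in\partial H(x_0)$. Then \eqref{support} gives $t-H(x)\le\Lambda|x-x_0|^2$, and \eqref{rhoup} gives $\rho_t\le C|x-x_0|^n$. So $x_0$ would be singular.

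Hence $0\notin\partial H(x_0)$. We separate this convex set from the origin, rotate the coordinates, and use the upper semicontinuity of $\partial H$. We find $\gamma>0$ such that
$$p\cdot e_n\le-\gamma\qquad\text{for all }p\in\partial H(x)\text{ and all }x\text{ near }x_0 .$$
Thus the Lipschitz function $H$ decreases at rate at least $\gamma$ in the direction $e_n$, and it is strictly decreasing along a cone of directions around $e_n$. As in the linear problem (\cite[Section 5]{ACS}), such a cone makes $\Gamma_t$ a Lipschitz graph $x_n=f$ near $x_0$. We have $H<t$ above the graph and $H>t$ below it, and
\begin{equation}\label{comp}
\gamma\,d\le\gamma\,|x_n-f|\le|t-H|\le C_1\,d .
\end{equation}
This identifies $S_t$ and, by Theorem~\ref{thm:density}, $\supp\mu_t$.

Let $x^1,x^2$ lie on the graph, and let $\bar x=\lambda x^1+(1-\lambda)x^2$. By Lemma~\ref{lem:semi}, $H(\bar x)\le t+\Lambda\lambda(1-\lambda)|x^1-x^2|^2$. By \eqref{comp}, $\bar x$ lies at most $\gamma^{-1}\Lambda\lambda(1-\lambda)|x^1-x^2|^2$ below the graph. Since $f$ is Lipschitz, this says that $f$ is semiconvex.

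The bounds \eqref{out} follow from \eqref{upper32}, Lemma~\ref{lem:nondeg}(a) and \eqref{comp}. The upper bound in \eqref{in} follows from \eqref{rhoup}. For the lower bound, Lemmas~\ref{lem:size} and~\ref{lem:nondeg}(b) show that $K_t(x)$ contains a ball of radius $c\,d$ centered at the origin, and also the point $c\,d^{1/2}p$, where $|p|\ge\gamma$. Their convex hull has volume at least $c\,d^{\,n-1}d^{1/2}$.
\end{proof}

The lower bound in \eqref{in} is incompatible with $\rho_t=O(|x-x_0|^n)$. The proof therefore shows that $x_0$ is singular if and only if $0\in\partial H(x_0)$. We can now estimate the singular set by a Sard-type argument for semiconvex functions (compare \cite{F}). For generic regularity when $n=1$, see \cite{KM} and \cite{CF}.

\begin{thm}\label{thm:generic}
Let $Q\in C^4$ and $n\ge2$. For almost every $t>0$, the singular points of $\Gamma_t$ form a closed set of zero $(n-2)$-dimensional Hausdorff measure. In particular, if $n=2$, then for almost every $t$ the set $S_t=\supp\mu_t$ is the closure of a Lipschitz open set with finitely many components.
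\end{thm}

\begin{proof}
Let $\Sigma=\{x: H(x)\le T,\ 0\in\partial H(x)\}$, a compact set. By \eqref{support},
\begin{equation}\label{flat}
|H(x)-H(x')|\le\Lambda|x-x'|^2\qquad\text{for }x,x'\in\Sigma .
\end{equation}
Let $x\in\Sigma$ be a point of Lebesgue density of $\Sigma$, and let $m$ be a positive integer. If $r$ is small, every ball of radius $r/m$ centered in $B_r(x)$ meets $\Sigma$. So each $x'\in\Sigma\cap B_r(x)$ can be reached from $x$ by $m$ steps of length at most $3r/m$ between points of $\Sigma$. By \eqref{flat}, $|H(x')-H(x)|\le9\Lambda r^2/m$. Hence the oscillation of $H$ on $\Sigma\cap B_r(x)$ is $o(r^2)$.

Let $0<\ep<1$. By Vitali's lemma, the density points can be covered by balls of radii $r_i<\ep$, with $\sum r_i^n\le C$, in each of which $H|_\Sigma$ oscillates by at most $\ep r_i^2$. The rest of $\Sigma$ is a null set. We cover it by balls of radii $r_i<\ep$ with $\sum r_i^n<\ep$, in each of which the oscillation is at most $4\Lambda r_i^2$. For every ball of the two families, let $J_i$ be the smallest closed interval containing the values of $H|_\Sigma$ in that ball. Then
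$$N_\ep(t)=\sum_{i:\ t\in J_i}r_i^{\,n-2}\qquad\text{satisfies}\qquad\int_0^TN_\ep(t)\,dt\le C\ep .$$
Along $\ep=2^{-j}$ we get $N_\ep(t)\to0$ for almost every $t\in(0,T)$. The balls with $t\in J_i$ cover $\Sigma\cap\Gamma_t$, which proves the first assertion. For $n=2$ it means that there are no singular points. The second assertion then follows from Theorem~\ref{thm:fb} and the compactness of $S_t$.
\end{proof}

Lemma~\ref{lem:nondeg} also controls the solution in the imaginary directions, at regular and singular points alike. This leads to a Markov--Bernstein inequality that improves at the edge of the support, as it does in one variable (see \cite{LL}).

\begin{thm}\label{thm:growth}
Let $Q\in C^4$ and $0<t\le T$.
\begin{itemize}
\item[(a)] For every $x_0\in\Gamma_t$ and $|z|<R$, we have $|V_t(z)-Q(x)|\le C|z-x_0|^{3/2}$.
\item[(b)] Let $P$ be a polynomial of degree at most $m$, $m\ge1$, with $|P|e^{-mQ}\le1$ on $\R^n$. Then, with $\delta(x)=\dist(x,\{\rho_1=0\})$,
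$$|\nabla(Pe^{-mQ})(x)|\le C\,m\,\big(\delta(x)^{1/2}+m^{-1/3}\big)\qquad\text{in }B_{R-1}.$$
\end{itemize}
\end{thm}

\begin{proof}
The function $\beta=(t-H)_+$ is Lipschitz in $\R^n$ by \eqref{Hlip}. We claim that
\begin{equation}\label{imag}
u_t(x+iy)\le C|y|\,(\beta(x)+|y|)^{1/2}\qquad\text{for }|z|\le R.
\end{equation}
If $H(x)>T+1$, then $\dist(x,S_t)\ge r_0$ by \eqref{Hlip}, and $\sigma_t(x)\ge c$. Applying \eqref{second} at $x$ with $w=iy$ we get $u_t(x+iy)\le C|y|^2$, which suffices. If $H(x)\le T+1$, Lemma~\ref{lem:nondeg}(a) gives
$$U_s(x)\le Q(x)-H(x)s+\sup_{\ep\ge0}\,(\ep s-c\,\ep^{3/2})\le Q(x)-H(x)s+Cs^3 .$$
By \eqref{vertical}, $u_t(x+iy)\le\beta s+Cs^3+M|y|^2/(2s)$. The choice $s=|y|(\beta+|y|)^{-1/2}$ proves \eqref{imag}.

(a) The upper bound for $u_t$ follows from \eqref{imag}, since $\beta(x_0)=0$. By Lemma~\ref{lem:basic}, $u_t(x+iy)\ge u_t(x)-\frac M2|y|^2$, so the lower bound follows from \eqref{upper32}.

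(b) Take $t=1$, so that $\beta\le C\delta$ and, by \eqref{loc}, $|P|\le e^{mV_1}$. Fix $x_0\in B_{R-1}$. Let $r^{-1}=m\,(\delta(x_0)^{1/2}+m^{-1/3})$, and note that $r\le m^{-2/3}$. By \eqref{imag}, the entire function
$$\phi(z)=P(z)\exp\big(-m\,[Q(x_0)+\nabla Q(x_0)\cdot(z-x_0)]\big)$$
satisfies $\log|\phi|\le Cmr\,(\delta(x_0)+r)^{1/2}\le C$ for $|z-x_0|\le r$. Cauchy's inequality gives $|\nabla\phi(x_0)|\le C/r$, and $\nabla\phi(x_0)=\nabla(Pe^{-mQ})(x_0)$.
\end{proof}

\section{Examples}

All our examples are of the form $Q(x)=\sum_jq_j(x_j)$, where the $q_j$ are smooth fields on $\R$. We mark the objects attached to $q_j$ with a superscript $j$, and we set
$$E^j(x,\xi)=\inf\{t>0: x\in S_t^j,\ \xi\in K_t^j(x)\}.$$
We claim that
\begin{equation}\label{product}
\rho_t(x)=\frac{n!}{(2\pi)^n}\Big|\Big\{\xi:\sum_jE^j(x_j,\xi_j)<t\Big\}\Big|\quad\text{a.e.},\qquad H(x)=\sum_jH^j(x_j).
\end{equation}

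Let $D_t=\{(x,\xi):\sum E^j(x_j,\xi_j)<t\}$. By Theorem~\ref{thm:density}, each set $\{E^j<\tau\}$ has area $2\pi\tau$. Hence $D_t$ has volume $(2\pi t)^n/n!$. If $(x,\xi)\in D_t$, choose $t_j>E^j(x_j,\xi_j)$ with $\sum t_j=t$. The competitor $\sum V^j_{t_j}(z_j)$ equals $Q$ at $x$, and so $x\in S_t$ and $\xi\in K_t(x)$. On the other hand $\int_{S_t}|K_t(x)|\,dx=(2\pi t)^n/n!$, because $\mu_t$ has mass $t^n$. The first formula follows.

The same competitors show that $H\le\sum H^j$. By the first formula, $\supp\mu_t$ lies in the closed set $\{\sum H^j\le t\}$. Since $\supp\mu_t$ contains $\{H<t\}$ for every $t$, we also get $H\ge\sum H^j$.

\subsection*{The Gaussian field}
For the field $x^2/2$ on $\R$, denote the solution by $v_t$. Its contact set is $I_t=[-\sqrt{2t},\sqrt{2t}]$, and its density is the semicircle $\pi^{-1}(2t-x^2)_+^{1/2}$ (see \cite{ST}). Thus $E(x,\xi)=(x^2+\xi^2)/2$. For $Q=|x|^2/2$ in $\R^n$, \eqref{product} gives
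$$\rho_t(x)=c_n\,(2t-|x|^2)_+^{n/2}.$$
No power of $\rho_t$ smaller than $2/n$ is Lipschitz, and the upper bound in \eqref{in} is attained. All free boundary points are regular, so by \eqref{out} the exponent $1/2$ in Theorem~\ref{thm:reg} is optimal.

\subsection*{A field with a flat bottom}
Let $q\ge0$ be a smooth field that vanishes on $[-1,1]$. The corresponding solution lies between $0$ and $t\,g_{[-1,1]}$. For $|x|\le1/2$, therefore, the contact time is zero and $E(x,\xi)\ge|\xi|/2$. Take
$$Q=q(x_1)+\dots+q(x_{n-1})+\tfrac12x_n^2 .$$
In the region where $|x_j|<1/2$ for $j<n$, \eqref{product} gives $H=x_n^2/2$ and $\rho_t\le C(t-x_n^2/2)_+^{\,n-1/2}$. The free boundary points in this region are regular, and the lower bound in \eqref{in} is attained.

\subsection*{A free boundary with a corner}
For the Laplacian, the free boundary is $C^{1,\alpha}$ near a non-degenerate point (\cite{ACS}). We show that here, for every $n\ge2$, it need not be $C^1$ at a regular point, even if $Q\in C^\infty$.

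Let $\chi$ be smooth and supported in $(2,5)$, with $0\le\chi\le1$ and $\chi=1$ on $[3,4]$. Put
$$q=\chi\,v_1+(1-\chi)\,x^2/2 .$$
This is a smooth field on $\R$, and $v_1\le q\le x^2/2$. Let $w_t$ be its solution and $H^q$ its contact time. For $t\le1$ we have $w_t=v_t$. Hence $H^q=x^2/2$ on $I_1$, while $H^q>1$ on $(\sqrt2,2]$.

Let $J=I_1\cup[3,4]$ and $\ep>0$. The function $w_{1+\ep}-v_1$ is subharmonic in $\C\setminus J$, vanishes on $J$, and grows like $\ep\log|z|$. So it is at most $\ep\,g_J$. On the circle $|z|=2$ we have $g_J<g_{I_1}$, and we can fix $\theta\in(0,1)$ with $g_J<\theta g_{I_1}$ there. For small $\ep$, by \eqref{super} and Lemma~\ref{lem:barrier}(a),
$$w_{1+\ep}\le v_1+\ep\,g_J\le v_1+\theta\ep\,g_{I_{1+\theta\ep}}\le v_{1+\theta\ep}\qquad\text{on }|z|=2 .$$
On $I_{1+\theta\ep}$ we also have $w_{1+\ep}\le x^2/2=v_{1+\theta\ep}$, and $v_{1+\theta\ep}$ is harmonic elsewhere. By the maximum principle, $w_{1+\ep}\le v_{1+\theta\ep}$ in the disc $|z|\le2$.

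Let $x$ be slightly larger than $\sqrt2$, and take $\ep=H^q(x)-1$, which is positive and small by \eqref{Hlip}. Then $x^2/2=w_{1+\ep}(x)\le v_{1+\theta\ep}(x)$, so $x\in I_{1+\theta\ep}$. That is,
$$H^q(x)-1\ge\theta^{-1}\big(\tfrac12x^2-1\big).$$
Since $H^q=x^2/2$ to the left of $\sqrt2$, the function $H^q$ is not differentiable at $\sqrt2$.

Finally, let $Q=q(x_1)+\frac12(x_2^2+\dots+x_n^2)$ and $x_0=(\sqrt2,0,\dots,0,\sqrt2)$. By \eqref{product}, $x_0\in\Gamma_2$, and $x_0$ is regular because $\partial_nH(x_0)\ne0$. Near $x_0$ the free boundary is the graph
$$x_n=\big(4-2H^q(x_1)-x_2^2-\dots-x_{n-1}^2\big)^{1/2},$$
which has a corner along $x_1=\sqrt2$.

\end{document}
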